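# A Gutzwiller trace formula for stationary space-times with horizons and ergoregions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We extend the trace formula of Strohmaier and Zelditch to Killing fields that are not everywhere timelike. Assume that null geodesics of zero energy are past incomplete, and that the coefficients are Gevrey near the set where the Killing field fails to be timelike. We prove that the quasinormal frequencies satisfy a polynomial counting bound, that $\sum e^{-i\lambda_jt}$ equals the flat trace of the wave propagator for $t>0$, and that its singularities are given by periodic null geodesics. This applies to every subextremal Kerr–de Sitter black hole. An example shows that the Gevrey assumption cannot be weakened to $C^\infty$.

## 1. Introduction

### Known results

Strohmaier and Zelditch [SZ1] consider a globally hyperbolic space-time with a closed Cauchy surface and a complete, everywhere timelike Killing field. They show that the trace of the Killing flow on $\ker\Box$ is singular only at $0$ and at periods of null geodesics, and they compute the leading singularities. This generalizes [DG].

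Islam [I] extended the formula to Dirac operators, McCormick [M] treated Kaluza–Klein space-times, and [SZ2] computes a further coefficient at $t=0$. All these works assume that the Killing field is timelike. The extension to black holes is raised as a problem in [SZ1].

In the presence of horizons, eigenvalues are replaced by quasinormal frequencies. The following is known.

- They form a discrete set, by Vasy [V] and, for all subextremal Kerr–de Sitter space-times, Petersen and Vasy [PV].
- Jézéquel [J1] proved that Schwarzschild–de Sitter space has $O(\tau^3)$ frequencies of modulus at most $\tau$. He left the Kerr–de Sitter case open, even for slow rotation.
- Oltman and Pineau [OP] proved a Poisson formula for each spherical harmonic on Schwarzschild–de Sitter space. Their global formula sums these after subtracting a counterterm in each harmonic.
- In a related static setting, Poisson formulae hold on manifolds with exactly hyperbolic ends [GZ, B].

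To my knowledge, neither a global trace formula nor a polynomial bound in discs was known for rotating Kerr–de Sitter black holes.

### Setting

Let $X$ be a compact connected manifold of dimension $d\ge1$, possibly with boundary. On $M=\mathbb R_t\times X$ take a smooth Lorentzian metric $g$ and a smooth real potential $V$, both invariant under $Z=\partial_t$. Put
$$\Box=\Box_g+V,\qquad \mathcal E=\{x\in X: g(Z,Z)\ge0\},$$
with the sign conventions of [SZ1]. We assume:

**(H1)** The covector $dt$ is timelike, and $t$ increases to the future. The boundary $\partial M$ is spacelike, and future-directed causal vectors point out of $M$ along it.

**(H2)** Every maximal null geodesic orthogonal to $Z$ is past incomplete.

**(H3)** $X$ is a smooth domain in a closed real-analytic manifold $Y$, and $g,V$ have Gevrey extensions to a neighbourhood $\Omega\subset Y$ of $\mathcal E$.

Here *Gevrey* means that locally $|\partial^\gamma f|\le C^{|\gamma|+1}(\gamma!)^\sigma$ for some finite $\sigma$. In examples, $\partial X$ lies just beyond the horizons, and (H2) expresses the red-shift effect. The setting of [SZ1] is the case $\partial X=\mathcal E=\emptyset$, where (H2) and (H3) impose no restriction.

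Define
$$\mathcal Q_\lambda=\{u\in C^\infty(M):\ \Box u=0,\ (Z+i\lambda)^ku=0\text{ for some }k\}.$$
The *quasinormal frequencies* $\lambda_j$ are the $\lambda$ with $\mathcal Q_\lambda\ne0$, repeated $\dim\mathcal Q_\lambda$ times.

Let $U(t)$, $t\geq0$, be the propagator acting on Cauchy data $(u,Zu)$. Its *flat trace* is
$$\Theta(t)=\int_X\big(U_{11}+U_{22}\big)(t,x,x),\qquad t>0 .$$
Section 2 shows that this is a well-defined distribution, with no renormalization.

Write $g=-N^2dt^2+h_{ij}(dx^i+\beta^idt)(dx^j+\beta^jdt)$ and set
$$p_\pm(x,\xi)=-\beta\cdot\xi\pm N|\xi|_h .$$
Let $\Phi_t$ be the Hamiltonian flow of $p_+$. It describes the future-directed null geodesics, parametrized by $t$, and $p_+$ is their Killing energy. Up to the direction of time, it is the flow on null geodesics used in [SZ1].

Let $\mathrm{Fix}_T$ be the set of fixed points of $\Phi_T$ over $X$ with $|p_+|=1$. Orbits of negative energy are included. We call $\mathrm{Fix}_T$ *clean* if its components are submanifolds of $\{|p_+|=1\}$ whose tangent spaces are the fixed spaces of $d\Phi_T$ on that hypersurface.

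### New results

**Theorem 1.** *Assume (H1)–(H3).*

**(a)** *The $\lambda_j$ lie in a half-plane $\operatorname{Im}\lambda\le c_0$, and $\#\{j:|\lambda_j|\le\tau\}=O(\tau^{n_0})$ for some $n_0$.*

**(b)** *In $\mathcal D'(0,\infty)$, with absolute convergence against every test function,*
$$\sum_j e^{-i\lambda_jt}=\Theta(t).$$

**(c)** *This distribution is smooth near every $T>0$ with $\mathrm{Fix}_T=\emptyset$. If $\mathrm{Fix}_T$ is clean, with components $F$, then near $T$ and modulo smooth functions,*
$$\sum_j e^{-i\lambda_jt}=2\operatorname{Re}\sum_F\int_0^\infty e^{-i\tau(t-T)}a_F(\tau)\,d\tau .$$
*Here $a_F$ is a classical symbol with leading term*
$$\frac1{2\pi}\Big(\frac{\tau}{2\pi i}\Big)^{(\dim F-1)/2}\,i^{-\sigma_F}\int_Fd\mu_F, \tag{1.1}$$
*where $\sigma_F$ and $d\mu_F$ are the Maslov index and canonical density of [DG]. In particular, if $\mathrm{Fix}_T$ consists of non-degenerate orbits $\gamma$, with primitive periods $T_\gamma^\#$ and Poincaré maps $P_\gamma$, then near $T$*
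$$\sum_j e^{-i\lambda_jt}=2\operatorname{Re}\sum_\gamma\frac1{2\pi i}\,\frac{i^{-\sigma_\gamma}\,T_\gamma^\#}{|\det(I-P_\gamma)|^{1/2}}\,(t-T-i0)^{-1}\mod L^1_{\rm loc}.$$

This contains the Gutzwiller formula of [SZ1]. It also gives a correspondence between light rings and quasinormal modes that needs no spatial symmetry.

**Corollary 2.** *Suppose $\mathrm{Fix}_T$ is clean, its largest component dimension is $d_*$, and the terms (1.1) with $\dim F=d_*$ have non-zero sum. Then there are $c,C>0$ such that, for each $\epsilon>0$ and all large $\tau$,*
$$\#\{j:\ |\operatorname{Re}\lambda_j-\tau|\le\tau^\epsilon,\ \operatorname{Im}\lambda_j\ge-C\log\tau\}\ge c\,\tau^{(d_*-1)/2}.$$

**Theorem 3.** *Every subextremal Kerr–de Sitter space-time, extended slightly across its future horizons, satisfies (H1)–(H3) with constant $V$. One may take any $Z=\partial_t+\omega\partial_\phi$ that is timelike on some sphere $r=r_0$ between the horizons. The choice $\omega=a/(r_0^2+a^2)$ always has this property.*

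**Theorem 4.** *On a region of two-dimensional de Sitter space satisfying (H1) and (H2), there is a smooth $V\geq0$ for which the counting bound in (a) fails. Moreover, $\sum_j|\int e^{-i\lambda_jt}\varphi\,dt|=\infty$ for every non-zero $\varphi\ge0$ in $C_c^\infty(0,\infty)$.*

We do not obtain a sharp exponent $n_0$. Asymptotically flat ends and the singularity at $t=0$ are not treated.

The plan is to make the time-averaged propagator trace class by an exponential weight, and then apply Lidskii's theorem. This idea comes from work of Jézéquel [J2] and Guedes Bonthonneau and Jézéquel [GJ] on Anosov flows. Absorption beyond the horizons is taken from [V]. We construct the weight by an elementary commutator argument, which needs Gevrey regularity only near $\mathcal E$.

We use the standard microlocal calculus [H], and write $\Psi^a=\Psi^a_{1,0}(Y)$. By Friedrichs' lemma, an operator of order at most one has equal minimal and maximal realizations on each Sobolev space. It therefore suffices to prove a priori estimates for smooth functions.

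## 2. Geometry and the flat trace

Fix a positive Gevrey density on $Y$ and finitely many real Gevrey vector fields $\Xi_i$ spanning $TY$. Put
$$\Delta=\sum\Xi_i^*\Xi_i,\qquad D=(1+\Delta)^{1/2},\qquad \|u\|_s=\|D^su\|_{L^2}.$$
Let $|\xi|^2$ be the principal symbol of $\Delta$.

### The propagator

Shrinking $\Omega$, extend $N>0$, $\beta$, $h$ and $V$ smoothly to $Y$. For $f=(u,\partial_tu)$, the equation $\Box u=0$ reads $\partial_tf=Af$, where $A$ is a matrix of differential operators. It generates a group $U_0(t)$ on
$$E^s=H^{s+1/2}(Y)\oplus H^{s-1/2}(Y).$$

Let $\mathsf r$ denote restriction to $X^\circ$. By (H1), a boundary defining function of $X$ decreases at a definite rate along future-directed causal curves near $\partial X$. Finite propagation speed has two consequences.

First, $U(t)\mathsf r=\mathsf rU_0(t)$ defines a semigroup on $\mathsf rE^0$. By Duhamel's formula,
$$(\partial_t-A)f=0\text{ over }X^\circ\quad\Longrightarrow\quad \mathsf rf(t)=U(t)\mathsf rf(0)\quad(t\ge0). \tag{2.1}$$

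Second, for each $t_0>0$ there is a real Gevrey $\chi\in C_c^\infty(X^\circ)$, equal to $1$ near all periodic orbits over $X$, with
$$\mathsf rU_0(t)=\mathsf rU_0(t)\chi^2\qquad(t\ge t_0). \tag{2.2}$$

### Half-waves

Regard $\tilde u=(\sqrt{\det h}/N)^{1/2}u$ as a half-density on $Y$. The wave equation becomes
$$(\partial_t-\mathcal L_\beta)^2\tilde u+\mathcal H\tilde u=0,$$
where $\mathcal H$ is a real symmetric differential operator with principal symbol $N^2|\xi|_h^2$. For large $C$ let $Q=(\mathcal H+C)^{1/2}$, and define $Sf=(w_+,w_-)$ by
$$w_\pm=Q^{1/2}\tilde u\pm iQ^{-1/2}(\partial_t-\mathcal L_\beta)\tilde u .$$
Then $S:E^s\to H^s(Y;\mathbb C^2)$ is an isomorphism.

Put $e=-[\mathcal L_\beta,Q^{1/2}]Q^{-1/2}\in\Psi^0$. Direct computation gives $(\partial_t-\mathcal L_\beta)w_\pm=\mp iQw_\pm+ew_\mp$, modulo terms of order $-1$. Hence
$$SAS^{-1}=-i\mathsf P+\mathsf E,\qquad \mathsf P=\operatorname{diag}(P_+,P_-),\qquad P_\pm=i\mathcal L_\beta\pm Q, \tag{2.3}$$
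where $\mathsf E\in\Psi^0$ has diagonal entries in $\Psi^{-1}$.

The $P_\pm$ are self-adjoint with principal symbols $p_\pm$. Their subprincipal symbols vanish, because those of $i\mathcal L_\beta$ and $\mathcal H$, and hence of $Q$, do.

We have $p_+-p_->0$ and $p_-(x,\xi)=-p_+(x,-\xi)$. In particular, the map $\xi\mapsto-\xi$ intertwines the two Hamiltonian flows.

### The red-shift

Let $\Sigma_\pm=\{(x,\xi):x\in X,\ \xi\ne0,\ p_\pm=0\}$. These sets are disjoint and antipodal. They lie over $\mathcal E$, since a null covector cannot annihilate a timelike vector. By (H1) they are invariant under the respective backward flows.

**Lemma 2.1.** *There is a real homogeneous polynomial $\ell(x,\xi)$ in $\xi$, of even degree $m\ge2$ and with Gevrey coefficients, such that $q=|\xi|\exp(2\ell/|\xi|^m)$ satisfies $H_{p_\pm}\log q<0$ on $\Sigma_\pm$.*

*Proof.* For $\rho=(x,\xi)$ write $|\rho|=|\xi|$. The affine parameter of a null geodesic is $\int N|\xi|_h^{-1}dt$. Thus (H2) implies that $|\Phi_{-t}\rho|$ is unbounded on $t\geq0$ for each $\rho\in\Sigma_+$.

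By homogeneity and compactness, there is $T_1$ such that each $\rho\in\Sigma_+$ doubles its length within backward time $T_1$. Iterating, $|\Phi_{-t}\rho|\ge c\,2^{t/T_1}|\rho|$. Choose $T_2$ with $|\Phi_{-T_2}\rho|\ge2|\rho|$ on $\Sigma_+$, and set
$$f(\rho)=\frac1{T_2}\int_0^{T_2}\log|\Phi_{-t}\rho|\,dt .$$
Then $H_{p_+}f\le-T_2^{-1}\log2$ on $\Sigma_+$.

The function $f-\log|\xi|$ is homogeneous of degree zero. Change it away from $\Sigma_+$ to make it even in $\xi$. The inequality then holds on $\Sigma_-$ for $H_{p_-}$ as well.

On $\{|\xi|=1\}$, approximate this even function in $C^1$ by an even polynomial in the variables $\xi(\Xi_i)$ with Gevrey coefficients. Make the polynomial homogeneous using powers of $|\xi|^2$, and call it $2\ell$. ∎

In particular, $\Sigma_\pm$ contain no periodic points. It follows that $\mathrm{Fix}_T$ is compact.

### The flat trace

The wavefront relation of $U_0(t)$ consists of the graphs of the two flows, with time frequency $-p_\pm$. There are no fixed points over $X$ with $p_\pm=0$ and $t>0$. By [H, Theorem 8.2.4], the kernel therefore restricts to the diagonal over $(0,\infty)\times X^\circ$.

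By (2.2), this restriction has compact support in $x$ for $t>t_0$. So $\Theta$ is well defined, and it is singular only at periods.

Write $U_0(\varphi)=\int\varphi(t)U_0(t)\,dt$, and likewise for other semigroups. For $\varphi\in C_c^\infty(t_0,\infty)$,
$$\langle\Theta,\varphi\rangle=\lim_{\epsilon\to0}\operatorname{tr}_{E^0}\big(e^{-\epsilon\Delta}\chi U_0(\varphi)\chi\big). \tag{2.4}$$
Indeed, the trace is the pairing of the kernels of $e^{-\epsilon\Delta}$ and $\chi U_0(\varphi)\chi$. The first family is bounded in $\Psi^0$, and its kernels converge to that of the identity in $\mathcal D'_{N^*\mathrm{diag}}$. The wavefront set of the second kernel misses $N^*\mathrm{diag}$, so the pairing passes to the limit.

## 3. Exponential weights

Let $\mathcal F$ be a finite set of scalar differential operators on $Y$ with Gevrey coefficients and specified orders. Assume that it is closed under adjoints and contains $\Delta$ and the $\Xi_i$.

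A *bracket of length $j$* is an iterated commutator of $j$ elements of $\mathcal F$, with any placement of parentheses. Its *order* is the sum of their orders minus $(j-1)$. It is a differential operator of at most that order, and it vanishes if the order is negative.

For $R\ge1$ put $D_R=(R^2+\Delta)^{1/2}$. Let $H^s_R$ be $H^s$ with the norm $\|D_R^su\|$. Unmarked norms refer to $L^2$. Constants in this section depend only on $\mathcal F$ unless indicated.

**Lemma 3.1.** *There is $C_1\geq1$ such that, for all integers $k\ge2$, all $R\ge k^{C_1}$, all real $|s|\le k$, and every bracket $F$ of length $j$ and order $f\ge0$,*
$$\|D_R^sFD_R^{-s}D^{-f}\|\le(2j)^{C_1j}.$$
*In particular, $F:H_R^{s+f}\to H_R^s$ satisfies the same bound.*

*Proof.* **Step 1.** Expand $F$ into at most $2^j$ products, and apply Leibniz' rule in a finite atlas. There are at most $(2j)^{Cj}$ terms, and each has at most $Cj$ derivatives falling on coefficients. The Gevrey estimates therefore bound the coefficients of $F$ by $(2j)^{Cj}$.

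The same count applies when coordinate derivatives are rewritten in terms of the $\Xi_i$. Writing $\Xi_I$ for a product of $|I|$ of these fields, we get
$$\|Fu\|\le(2j)^{Cj}\max_{|I|\le f}\|\Xi_Iu\|. \tag{3.1}$$

**Step 2.** Put $n_l(u)=\max_{|I|\le l}R^{l-|I|}\|\Xi_Iu\|$. Ellipticity gives $n_l(u)\le C\|D_R^lu\|$ for $l\le2$, uniformly in $R\ge1$.

The commutator $[\Delta,\Xi_I]$ is a sum over the non-empty subwords $J$ of $I$. Each term is, up to sign, a bracket of length $|J|+1$ and order $2$ composed with $\Xi_{I\setminus J}$. Apply the case $l=2$ to $\Xi_Iu$ and use (3.1):
$$n_{l+2}(u)\le Cn_l(D_R^2u)+C\sum_{i=1}^l l^i(2i+2)^{C(i+1)}R^{-i}\,n_{l+2}(u).$$
For $R\ge(2l+2)^{C'}$ the last term can be absorbed. By induction, $n_l(u)\le C^l\|D_R^lu\|\le(CR)^l\|u\|_l$.

Together with (3.1), this gives $\|FD^{-f}\|\le(2j)^{C_0j}$. The same holds for $F^*$. Interpolation yields
$$\|D^{-t}FD^{t-f}\|\le(2j)^{C_0j}\qquad(0\le t\le f). \tag{3.2}$$

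**Step 3.** We have
$$D_R^{2k}FD_R^{-2k}=\sum_{i=0}^k\binom ki\operatorname{ad}_\Delta^i(F)\,D_R^{-2i},$$
$$D_R^{-2k}FD_R^{2k}=\sum_{i=0}^k\binom ki(-1)^iD_R^{-2i}\operatorname{ad}_\Delta^i(F).$$
Use (3.2) and $\|D^iD_R^{-2i}\|\le R^{-i}$. After multiplication on the right by $D^{-f}$, each sum has norm at most
$$\sum_{i=0}^k (k/R)^i\,(2(i+j))^{C_0(i+j)}\le(4j)^{2C_0j}\sum_{i=0}^k\big(k(4k)^{2C_0}/R\big)^i .$$
For large $C_1$, this proves the claim at $s=\pm2k$. The three-lines theorem gives the intermediate values. ∎

Now take $L_0,L_1\in\mathcal F$ of order $m\geq1$. For $0<\alpha\le1/4$ put
$$L=L_0+\alpha L_1,\qquad \Lambda=L^*D^{\alpha-2m}L\in\Psi^\alpha,\qquad K=e^{-\Lambda}.$$

**Proposition 3.2.** *There is $\alpha_0>0$, depending only on $\mathcal F$, such that the following hold for $\alpha\le\alpha_0$.*

1. *On each $H^s$, the operator $K$ is bounded and injective, with dense range.*
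2. *Let $T\in\mathcal F$ have order $a$, or let $T=F^*D^{\alpha-2m}F$ with $F\in\mathcal F$ of order $m$ and $a=\alpha$. Then $TK=KT_\Lambda$ for an operator $T_\Lambda$ with $T_\Lambda-T-[\Lambda,T]\in\Psi^{a-2+2\alpha}$.*
3. *For $R\ge1$, $\ \|1_{D\le R}\,w\|\le C_\alpha e^{C_\alpha R^\alpha}\|Kw\|_{-1}$.*

*Proof.* (1) The operator $\Lambda$ is non-negative and self-adjoint, and $D^s\Lambda D^{-s}-\Lambda$ is bounded. So $e^{-t\Lambda}$ is an analytic semigroup on each $H^s$. If $Kw=0$, then $e^{-t\Lambda}w$ vanishes for $t\ge1$, hence for all $t>0$, and $w=0$. Duality gives dense range.

(2) Put $T_k=\operatorname{ad}_\Lambda^kT\in\Psi^{a-k(1-\alpha)}$. Fix $\nu\in\mathbb N$. Below, $k$ is large depending on $\nu$ and $\alpha$.

*Low frequencies.* Factor
$$D_R^s\Lambda D_R^{-s-\alpha}=(D_R^sL^*D_R^{-s}D^{-m})\,(D^\alpha D_R^{-\alpha})\,(D^{-m}D_R^{s+\alpha}LD_R^{-s-\alpha}).$$
Lemma 3.1 and its adjoint give
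$$\|\Lambda\|_{H_R^{s+\alpha}\to H_R^s}\le C\qquad(0\le s\le k-1,\ R\ge k^{C_1}). \tag{3.3}$$
The corresponding bound holds for $T$. Expanding $T_k=\sum_i\pm\binom ki\Lambda^iT\Lambda^{k-i}$, we obtain
$$\|D^\nu T_kD^\nu1_{D\le R}\|\le C^kR^{\alpha k+a+2\nu}\qquad(R\ge k^{C_1}). \tag{3.4}$$

*High frequencies.* Consider words in the following letters, where $\mu\ge0$:

- brackets, with their orders, and with size equal to their length;
- $G_\mu=(\mu+D^2)^{-1}$, with order $-2$ and size $1$;
- $G'_\mu=(1+\mu)^{1/4}G_\mu$, with order $-3/2$ and size $1$.

Order and size are added over the letters of a word. We have
$$D^{\alpha-2m}=\frac{\sin(\pi\alpha/2)}{\pi}\,G_0^{m-1}\int_0^\infty G'_\mu\,\frac{\mu^{\alpha/2-1}\,d\mu}{(1+\mu)^{1/4}},$$
and the measure is finite. So $\Lambda$ is an integral of words of bounded size and order $1/2$. The same holds for $T$, with order at most $a+1/2$.

Resolvent letters commute with each other, and the commutator of two brackets is a bracket. Also,
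$$[G_\mu,F]=-G_\mu[\Delta,F]G_\mu,\qquad [G'_\mu,F]=-G'_\mu[\Delta,F]G_\mu .$$
Thus commuting two letters lowers the total order by one and raises the total size by at most two. The commutator of two words has one term for each pair of letters. By induction, $T_k$ is an integral of words of size at most $Ck$ and order at most $a+1/2-k/2$, against a measure of total variation at most $(C_\alpha k)^k$.

Estimate these words on the scale $H^s_{R_0}$, with $R_0=(C'k)^{C_1}$ and $C'$ so large that only indices $|s|\le C'k$ occur. A letter of order $f$ and size $j$ maps $H_{R_0}^{s+f}$ to $H_{R_0}^s$ with norm at most $k^{Cj}$. For brackets this is Lemma 3.1, and for resolvent letters the norm is at most $R_0^2$. Also, $D^t:H_{R_0}^{s+t}\to H_{R_0}^s$ has norm at most one for $t\geq0$.

Since $\nu+k/4+a+1/2-k/2\le0$, it follows that
$$\|D^\nu T_kD^{k/4}\|\le k^{C_2k}. \tag{3.5}$$
The constant $C_2$ is independent of $\alpha$ and $\nu$, because we may assume $k\ge C_\alpha$.

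*Summation.* Set $C_3=\max(C_1,8C_2)$, $\alpha_0=1/(4C_3)$ and $R=k^{C_3}$. By (3.4) and (3.5), for large $k$,
$$\|D^\nu T_kD^\nu\|\le C^kk^{k/4+C_3(a+2\nu)}+k^{C_2k}R^{\nu-k/4}\le k^{k/2}.$$
Hence, for every $\nu$, a tail of $T(t)=\sum t^kT_k/k!$ converges as an entire function with values in $\mathcal L(H^{-\nu},H^\nu)$. So $T(t)$ is a pseudodifferential operator with this asymptotic expansion, and $T'(t)=[\Lambda,T(t)]$.

For smooth $w$, the derivative of $e^{-t\Lambda}T(t)e^{-(1-t)\Lambda}w$ vanishes on $[0,1]$. This proves (2) with $T_\Lambda=T(1)$.

(3) Let $f=1_{D\le R}f$ and $R_k=\max(R,(k+2)^{C_1})$. By (3.3), $\|\Lambda^kf\|_1\le C^{k+1}R_k^{\alpha k+1}\|f\|$. Since $\alpha C_1\le1/4$, the sum $f'=\sum\Lambda^kf/k!$ satisfies
$$Kf'=f,\qquad \|f'\|_1\le C_\alpha e^{C_\alpha R^\alpha}\|f\|.$$
Now use $\langle w,f\rangle=\langle Kw,f'\rangle$. ∎

## 4. Proof of Theorem 1(a) and (b)

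### The weight and the absorbing term

Fix $t_0>0$, and take $\chi$ as in (2.2). Choose real Gevrey cutoffs $\chi_0,\chi_1\in C_c^\infty(\Omega)$, with $\chi_0=1$ near $\mathcal E$ and $\chi_1=1$ near $\operatorname{supp}\chi_0$.

Choose a real Gevrey function $b$ that vanishes on $X$ and equals $1$ outside a small neighbourhood of $X$. If this neighbourhood is small enough, Lemma 2.1 and compactness give
$$\chi_0=1\ \text{ and }\ H_{p_\pm}\log q<0\quad\text{near }\{p_\pm=0,\ b=0\}. \tag{4.1}$$

Let $L_0=\chi_0\Delta^{m/2}$, and let $L_1$ be $\chi_0$ times a Gevrey differential operator with principal symbol $\ell$. Let $\mathcal F$ consist of
$$\Delta,\quad \Xi_i,\quad L_0,\quad L_1,\quad D^m\circ b,\quad \chi,\quad \chi_1A_{ij}$$
and their adjoints. The operator $D^m\circ b$ is differential because $m$ is even.

The principal symbol of $\Lambda$ is $G=\chi_0^2|\xi|^\alpha(1+\alpha\ell/|\xi|^m)^2$. Near the sets in (4.1),
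$$H_{p_\pm}\log G=\alpha H_{p_\pm}\log q+O(\alpha^2).$$
Fix $\alpha\le\alpha_0$ so small that $H_{p_\pm}G<0$ on those sets. From now on constants may depend on $\alpha$.

Put
$$\Gamma=bD^\alpha b=(D^mb)^*D^{\alpha-2m}(D^mb),\qquad \tilde A=A-\kappa\Gamma,$$
where $\kappa>0$ is chosen below. By (2.3), $S\tilde AS^{-1}$ and its adjoint are dissipative up to a constant on every $H^s$. So $\tilde A$ generates a semigroup $\tilde U(t)$ on every $E^s$. By (2.1),
$$\mathsf r\tilde U(t)=U(t)\mathsf r. \tag{4.2}$$

The products of $(1-\chi_1)A_{ij}$ with $\Lambda$ vanish in both orders, so these operators commute with $K$. Proposition 3.2 applies to the remaining terms of $\tilde A$. It gives an operator $B$ with $\tilde AK=KB$ and
$$\mathsf B:=SBS^{-1}=-i\mathsf P+\mathsf G-\kappa\Gamma\mod\Psi^0,\qquad \mathsf G=S[\Lambda,A]S^{-1}\in\Psi^\alpha .$$
The diagonal entries of the principal symbol of $\mathsf G$ are $H_{p_\pm}G$. Indeed, $S\Lambda S^{-1}-\Lambda$ has order $\alpha-1$, and the matrix commutator of its symbol with $\operatorname{diag}(p_+,p_-)$ has zero diagonal.

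We will use the following fact twice.

**(P)** *Let $\mathsf m$ be a Hermitian $2\times2$ symbol, homogeneous of degree zero, whose $\pm$ diagonal entry is positive on $\{p_\pm=0,\ b=0\}$. Then for large $\kappa$,*
$$\mathsf m+\kappa\big(b^2+|\xi|^{-2}\operatorname{diag}(p_+^2,p_-^2)\big)>0 .$$

To see this, note that the second form is non-negative. Since $p_+$ and $p_-$ never vanish together, $\mathsf m$ is positive on its kernel. Compactness gives the claim.

Fix $\kappa$ by applying (P) to $\mathsf m=-|\xi|^{-\alpha}\operatorname{Re}\sigma(\mathsf G)$, where $\operatorname{Re}$ denotes the Hermitian part.

### Resolvent estimates

**Lemma 4.1.** *There is $c_0\geq1$ such that, for $\operatorname{Re}z\ge c_0$, the operators $z-\tilde A$ and $z-B$ are invertible on $E^0$, and*
$$\|(z-B)^{-1}\|_{E^0\to E^{\alpha/2}}\le Ce^{C|z|^\alpha}.$$

*Proof.* Put $s=\alpha/2-1$, so that $s+\alpha<0$. Gårding's inequality gives
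$$c\|w\|_{\alpha/2}^2\le-\operatorname{Re}\langle\mathsf Bw,w\rangle+\kappa\|\mathsf Pw\|_s^2+C\|w\|^2 .$$
Since $\mathsf B+i\mathsf P\in\Psi^\alpha$, we have $\|\mathsf Pw\|_s\le\|(z-\mathsf B)w\|+|z|\|w\|_s+C\|w\|$. Therefore
$$c\|w\|_{\alpha/2}^2+(\operatorname{Re}z-C)\|w\|^2\le C\|(z-\mathsf B)w\|^2+C|z|^2\|w\|_s^2. \tag{4.3}$$

For real $z>0$, the real part of $\langle(z-\mathsf B)w,w\rangle_{H^s}$ gives
$$z\|w\|_s\le\|(z-\mathsf B)w\|_s+C\|w\|_{s+\alpha}.$$
Substituting in (4.3), we get $\|w\|_{\alpha/2}\le C\|(z-\mathsf B)w\|$ for large real $z$. The same argument applies to $\mathsf B^*$. So $z-B$ is invertible for such $z$, and $B$ has compact resolvent.

Take $c_0$ large, and in particular larger than the growth bound of $\tilde U$ on $E^0$. If $\operatorname{Re}z\ge c_0$ and $(z-B)w=f$, then $Kw=(z-\tilde A)^{-1}Kf$. Thus $\|Kw\|_{E^0}\le C\|f\|_{E^0}$. In particular $z-B$ is injective, and hence invertible.

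By (4.3), for any $R\geq1$,
$$\|w\|_{E^{\alpha/2}}\le C\|f\|_{E^0}+C|z|R^{-1}\|w\|_{E^{\alpha/2}}+C|z|\,\|1_{D\le R}w\| .$$
Take $R=2C|z|$ and apply Proposition 3.2(3). ∎

**Lemma 4.2.** *Given $\tau>0$, for all large $s$ the resolvent of $\tilde A$ on $E^s$ is meromorphic in $\operatorname{Re}z>-\tau$, with poles of finite rank.*

*Proof.* Let $W$ be an invertible classical operator with principal symbol $q^s$. Then
$$\mathsf A_s:=WS\tilde AS^{-1}W^{-1}=-i\mathsf P+\mathsf G_s-\kappa\Gamma\mod\Psi^{\alpha-1},$$
where $\mathsf G_s\in\Psi^0$ has principal symbol $s\operatorname{diag}(H_{p_\pm}\log q)+\sigma(\mathsf E)$.

By (4.1), for large $s$ we can apply (P) to $\operatorname{Re}(z-\sigma(\mathsf G_s))$ whenever $\operatorname{Re}z>-\tau$. Call the resulting constant $\kappa'$. We have
$$\kappa'\|bw\|^2\le\kappa\langle\Gamma w,w\rangle+C\|w\|_{-1}^2,$$
$$\|\mathsf Pw\|_{-1}\le\|(z-\mathsf A_s)w\|+C_z\|w\|_{\alpha-1}.$$
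Gårding's inequality now gives
$$\|w\|\le C_z\big(\|(z-\mathsf A_s)w\|+\|w\|_{-1/4}\big),$$
and likewise for the adjoint. So $z-\mathsf A_s$ is Fredholm. It is invertible for large real $z$, and the analytic Fredholm theorem applies. ∎

### Identification of the spectrum

Let $\mathscr H=KE^0$, with $\|Kw\|_{\mathscr H}=\|w\|_{E^0}$. Let $\mathscr H_X=\mathsf r\mathscr H$, with the quotient Hilbert norm.

By Lemma 4.1, $(c_0-\tilde A)^{-1}$ acts on $\mathscr H$. Its singular values are $O(j^{-\alpha/(2d)})$, since this holds for the embedding $E^{\alpha/2}\subset E^0$. By (4.2), it induces on $\mathscr H_X$ the operator
$$\mathcal R=\int_0^\infty e^{-c_0t}U(t)\,dt,$$
with the same bound on singular values. This operator is injective, being the restriction of a semigroup resolvent.

We identify elements of $\mathcal Q_\lambda$ with their Cauchy data.

**Lemma 4.3.** *Let $z_0=-i\lambda$. If $\operatorname{Re}z_0\ge c_0$, then $\mathcal Q_\lambda=0$. Otherwise, $\mathcal Q_\lambda$ is the generalized eigenspace of $\mathcal R$ on $\mathscr H_X$ for the value $(c_0-z_0)^{-1}$.*

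*Proof.* Let $\Pi$ and $\Pi_s$ be the Riesz projections at $z_0$ of $B$ on $E^0$ and of $\tilde A$ on $E^s$, with $s$ large. Both have finite rank.

For smooth $w$, meromorphic continuation of $(z-\tilde A)^{-1}Kw=K(z-B)^{-1}w$ gives $\Pi_sKw=K\Pi w$. Since $C^\infty$ is dense in $E^0$ and $KC^\infty$ is dense in $E^s$,
$$\operatorname{Ran}\Pi_s=K\operatorname{Ran}\Pi .$$
This holds for all large $s$, so the space consists of smooth functions. A power of $\tilde A-z_0$ annihilates it, and $\mathsf r\tilde A=A\mathsf r$. Hence $\mathsf rK\operatorname{Ran}\Pi\subset\mathcal Q_\lambda$.

Conversely, extend $f\in\mathcal Q_\lambda$ to a smooth $\tilde f$ on $Y$. By (2.1) and (4.2), for large $\operatorname{Re}z$,
$$\mathsf r(z-\tilde A)^{-1}\tilde f=\sum_{k\geq0}(z-z_0)^{-k-1}(A-z_0)^kf .$$
The sum is finite. Continuing meromorphically and taking residues gives $f=\mathsf r\Pi_s\tilde f$. So $\mathcal Q_\lambda=\mathsf rK\operatorname{Ran}\Pi$, which vanishes if $\operatorname{Re}z_0\ge c_0$.

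Finally, the surjection $\mathsf rK:E^0\to\mathscr H_X$ intertwines the compact operators $(c_0-B)^{-1}$ and $\mathcal R$. It therefore intertwines their Riesz projections. ∎

Weyl's inequality between eigenvalues and singular values now proves **(a)**, with $n_0=2d/\alpha$.

### The trace

Let $\varphi\in C_c^\infty(t_0,\infty)$ be Gevrey of order $2$, and put $\check\varphi(z)=\int e^{tz}\varphi(t)\,dt$. On the line $\operatorname{Re}z=c_0$ we have $|\check\varphi(z)|\le Ce^{-c|z|^{1/2}}$. Fourier inversion gives
$$\tilde U(\varphi)=\frac1{2\pi i}\int_{\operatorname{Re}z=c_0}\check\varphi(z)(z-\tilde A)^{-1}dz .$$
Since $\alpha<1/2$, Lemma 4.1 shows that the integral converges in $\mathcal L(\mathscr H)$. Moreover, for every $l$,
$$\tilde U(\varphi)=(c_0-\tilde A)^{-l}\,\tilde U\big((c_0+\partial_t)^l\varphi\big).$$
Taking $l>2d/\alpha$ shows that $\tilde U(\varphi)$ is trace class on $\mathscr H$. Hence $U(\varphi)$ is trace class on $\mathscr H_X$. We compute its trace in two ways.

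*Spectral side.* A generalized eigenspace of $U(\varphi)$ with non-zero eigenvalue is finite-dimensional and invariant under the injective operator $\mathcal R$. By Lemma 4.3, it lies in a finite sum of spaces $\mathcal Q_\lambda$. On $\mathcal Q_\lambda$, the only eigenvalue of $U(\varphi)$ is $\check\varphi(-i\lambda)$. By Lidskii's theorem the trace is the sum of the eigenvalues with algebraic multiplicity, so
$$\operatorname{tr}_{\mathscr H_X}U(\varphi)=\sum_j\check\varphi(-i\lambda_j). \tag{4.4}$$

*Geometric side.* By Proposition 3.2, multiplication by $\chi$ is bounded on $\mathscr H$. So $\iota(\mathsf rw)=\chi w$ defines a bounded map $\iota:\mathscr H_X\to\mathscr H$. By (2.2) and (4.2), $U(\varphi)=\mathsf r\tilde U(\varphi)\chi\iota$. Cyclicity of the trace gives
$$\operatorname{tr}_{\mathscr H_X}U(\varphi)=\operatorname{tr}_{\mathscr H}\mathcal T,\qquad \mathcal T=\chi\tilde U(\varphi)\chi=\chi U_0(\varphi)\chi .$$

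Since $\Delta_\Lambda-\Delta$ has order $1+\alpha<2$, the operator $-\Delta_\Lambda$ generates a strongly continuous semigroup on $E^0$, and $e^{-\epsilon\Delta}K=Ke^{-\epsilon\Delta_\Lambda}$. Thus $e^{-\epsilon\Delta}\to1$ strongly on $\mathscr H$, and $e^{-\epsilon\Delta}\mathcal T\to\mathcal T$ in trace norm on $\mathscr H$.

The operator $e^{-\epsilon\Delta}\mathcal T$ is smoothing, so it is also trace class on $E^0$. Because $\mathscr H$ is dense in $E^0$, its Riesz projections at non-zero eigenvalues have the same ranks on the two spaces. By Lidskii's theorem its two traces agree. Now (2.4) gives $\operatorname{tr}_{\mathscr H}\mathcal T=\langle\Theta,\varphi\rangle$.

With (4.4), this proves (b) for Gevrey test functions. For arbitrary $\varphi$ supported in a fixed compact subset of $(0,\infty)$, integration by parts gives
$$|\check\varphi(-i\lambda)|\le C_n\|\varphi\|_{C^n}(1+|\lambda|)^{-n}\qquad(\operatorname{Im}\lambda\le c_0).$$
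By (a), the series therefore converges absolutely and defines a distribution. Gevrey test functions are dense and $t_0$ was arbitrary, so **(b)** follows. ∎

## 5. Singularities

**Proof of Theorem 1(c).** The statement on singular support was proved in Section 2. For the expansion we use the following result [DG, Theorem 4.5].

> Let $P$ be a positive, elliptic, self-adjoint classical operator of order one on a closed manifold, with zero subprincipal symbol. A clean component $F$ of the time-$T$ fixed set on the unit energy surface contributes $\int_0^\infty e^{-i\tau(t-T)}a_F(\tau)\,d\tau$ to $\operatorname{tr}e^{-itP}$, with leading term (1.1).

This contribution is computed microlocally near $F$ by the clean composition calculus. Inserting a classical order-zero factor whose principal symbol is $1$ near $F$ changes only the lower-order terms.

Since $p_+-p_-$ is elliptic, the off-diagonal terms in (2.3) can be removed, order by order, by conjugation with an invertible element of $1+\Psi^{-1}$ (see [T]). The result is $-i\operatorname{diag}(P'_+,P'_-)$ modulo smoothing operators, with $P'_\pm-P_\pm\in\Psi^{-1}$. By Egorov's theorem, $e^{itP_\pm}e^{-itP'_\pm}$ is a smooth family in $1+\Psi^{-1}$.

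Pseudodifferential factors can be moved cyclically in a flat trace. This holds for smooth kernels, and extends by continuity under the wavefront condition. Hence, modulo smooth functions on $t>t_0$,
$$\Theta(t)=\sum_\pm\operatorname{tr}^\flat\big(e^{-itP_\pm}B_\pm(t)\big).$$
Here $B_\pm(t)$ are classical of order zero, with principal symbol $\chi^2$ and microsupport over $\operatorname{supp}\chi$.

Only fixed points contribute to the singularities, and $p_\pm\ne0$ at these points. Since $\Theta$ is real, it is twice the real part of its positive-frequency part. That part comes from the fixed points with $p_\pm>0$.

The map $\xi\mapsto-\xi$ identifies the fixed points with $p_->0$ with those of $\Phi_T$ having $p_+<0$. So each component $F$ of $\mathrm{Fix}_T$ occurs exactly once in the positive-frequency part.

Near the corresponding cone, $P_\pm$ agrees microlocally with a positive elliptic self-adjoint operator. The propagators also agree microlocally there for bounded times, because the cone is flow-invariant. Since $\chi=1$ near $F$, the quoted result gives (1.1).

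For a non-degenerate orbit, $\int d\mu_\gamma=T^\#_\gamma|\det(I-P_\gamma)|^{-1/2}$ by [DG]. Finally, $\int_0^\infty e^{-i\tau s}d\tau=-i(s-i0)^{-1}$, and the lower-order terms give locally integrable functions. ∎

**Proof of Corollary 2.** This is the usual argument for deducing lower bounds from a trace formula, due to Ikawa and to Sjöstrand and Zworski [SjZ].

Take $\varphi\in C_c^\infty(T/2,\infty)$, supported close to $T$, with $\varphi(T)=1$. By (c), $|\langle\Theta,e^{i\tau t}\varphi\rangle|\ge c\tau^{(d_*-1)/2}$ for large $\tau$. In (b), the term belonging to $\lambda_j$ is at most
$$C_n\,e^{\frac T2\min(\operatorname{Im}\lambda_j,0)}(1+|\lambda_j-\tau|)^{-n}.$$
By (a), the terms with $|\operatorname{Re}\lambda_j-\tau|>\tau^\epsilon$ sum to $o(1)$. So do those with $\operatorname{Im}\lambda_j<-C\log\tau$, provided $CT/2>n_0$. Each remaining term is bounded, and the claim follows. ∎

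## 6. Kerr–de Sitter: proof of Theorem 3

Let $\Lambda_c>0$, $M_0>0$ and $a$ be the cosmological constant, mass and rotation parameter. Put
$$\mu=(r^2+a^2)\big(1-\tfrac{\Lambda_c}3r^2\big)-2M_0r,\qquad k=1+\tfrac{\Lambda_c}3a^2,\qquad c_\theta=1+\tfrac{\Lambda_c}3a^2\cos^2\theta .$$
In the subextremal case, the two largest roots $0<r_e<r_c$ of $\mu$ are simple, and $\mu>0$ between them. Take $X=I\times S^2$, where $I=[r_e-\delta,r_c+\delta]$ and $\delta$ is small.

In horizon-crossing coordinates [PV], the dual metric is given by
$$(r^2+a^2\cos^2\theta)\,g^{-1}=\mu\xi_r^2-2fW\xi_r-\frac{1-f^2}{\mu}W^2+\mathcal K, \tag{6.1}$$
$$W=k\big((r^2+a^2)\xi_t+a\xi_\phi\big),\qquad \mathcal K=c_\theta\xi_\theta^2+\frac{k^2(a\sin^2\theta\,\xi_t+\xi_\phi)^2}{c_\theta\sin^2\theta}.$$
Here $f(r)$ is any smooth function with $f(r_e)=-1$ and $f(r_c)=1$. The function $\mathcal K\geq0$ extends analytically over the poles.

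**(H1) and (H3).** Take $f=\mp\psi\,(1-\mu/r_e^2)^{1/2}$ near the inner and outer ends of $I$ respectively, and $f=0$ elsewhere. Here $0\le\psi\le1$ is a Gevrey cutoff, equal to $1$ near $\{\mu\le0\}$ and supported close to that set. Then $g$ is Gevrey, and
$$\frac{1-f^2}\mu\ge\min\Big(\frac1{r_e^2},\frac1{r^2+a^2}\Big)>\frac{a^2}{(r^2+a^2)^2}.$$
By (6.1), $dt$ is timelike.

At the ends of $I$ we have $\mu<0$, so $dr$ is timelike there. Also, $g^{-1}(dr,dt)$ has the sign of $-f$. This gives the outflow condition. Replacing $\phi$ by $\phi-\omega t$ makes $Z$ the coordinate field $\partial_t$. We keep the original coordinates for the remaining computation.

**The choice $\omega=a/(r_0^2+a^2)$.** Covectors annihilating $Z$ have $W=0$ at $r_0$. On them (6.1) equals $\mu\xi_r^2+\mathcal K$, which is positive definite. So $Z$ is timelike on $r=r_0$.

**(H2).** The absence of zero-energy trapping for this choice of $\omega$ is due to [PV]. We give a direct proof of (H2) for all the stated $Z$.

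Use one half of (6.1) as the Hamiltonian. On null geodesics its flow parameter is comparable to the affine parameter. The quantities $\xi_t,\xi_\phi,\mathcal K$ are conserved. We have $\dot r=\mu\xi_r-fW$, and
$$\dot r^2=\mathcal P(r):=W^2-\mu\mathcal K,\qquad \ddot r=\tfrac12\mathcal P'(r).$$
Orthogonality to $Z$ means $\xi_t=-\omega\xi_\phi$.

Suppose first that $(\xi_\phi,\mathcal K)\ne(0,0)$. Then $\mathcal P(r_0)<0$. Otherwise we could solve for a real $\xi_r$ at $r_0$, keeping the other variables fixed, and obtain a non-zero null covector annihilating a timelike vector. Hence $\mathcal K>0$, and $\mathcal P$ is positive at both ends of $I$.

The quartic $\mathcal P$ has no cubic term, so its four roots cannot all lie in $I\subset(0,\infty)$. It therefore has exactly two roots in $I$. They are simple, and $\mathcal P<0$ between them. A solution of the radial equations thus has at most one turning point, and cannot stay in $I$ on a half-line of parameters. The geodesic is past incomplete.

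If $\xi_\phi=\mathcal K=0$, the covector is $\xi_r\,dr$ and $\mu(r)=0$. Future orientation means $f\xi_r<0$, which at either horizon is equivalent to $\mu'\xi_r>0$. Since $\dot\xi_r=-\mu'\xi_r^2/2$, the solution blows up at a finite negative parameter. ∎

The inequality of Lemma 2.1 implies exponential growth of $|\xi|$ in the past, and hence (H2). It is also an open condition. So Theorem 1 applies as well to small stationary perturbations of Kerr–de Sitter that satisfy (H3).

## 7. Smoothness is not enough: proof of Theorem 4

We use the familiar instability of quasinormal frequencies under a small, distant bump in the potential. Counterexamples in a similar spirit for hyperbolic maps appear in [J3].

Take $X=[-2,2]$ and $g=-dt^2+(dx-x\,dt)^2$. Null curves satisfy $\dot x=x\pm1$, and $\dot\xi=-\xi$. So (H1) and (H2) hold.

On $|x|<1$ put $x=\tanh y$, $t'=t+\log\cosh y$ and $\mathcal V=V/\cosh^2y$. The wave equation becomes $(\partial_{t'}^2-\partial_y^2+\mathcal V)u=0$, and
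$$e^{z(t'\pm y)}=e^{zt}(1\mp x)^{-z}. \tag{7.1}$$

Fix a non-zero $\eta\ge0$ in $C_c^\infty(0,1)$. Set
$$\mathcal V(y)=\sum_{j\ge1}e^{-2n_jy_j}\eta(y-y_j),$$
where $n_1=y_1=2$, and $n_{j+1}>n_j+2$ and $y_{j+1}>y_j+1$ are chosen below. Every derivative of $\mathcal V$ decays faster than any exponential. So $V$, extended by zero, is smooth on $X$.

For $z\ne0$, let $v$ solve $v''=(z^2+\mathcal V)v$ with $v=e^{zy}$ for $y<0$. As $y\to\infty$, it equals $a(z)e^{zy}+b(z)e^{-zy}$ up to an error that decays faster than any exponential, with all derivatives. The coefficients are
$$a(z)=1+\frac1{2z}\int e^{-zy}\mathcal Vv\,dy,\qquad b(z)=-\frac1{2z}\int e^{zy}\mathcal Vv\,dy .$$
If $a(z)=0$, then by (7.1) $e^{zt'}v$ extends to a smooth solution on $M$. Thus $\lambda=iz$ is a quasinormal frequency.

Let $a_j,b_j$ be the coefficients for the $j$-th partial sum of $\mathcal V$. They are holomorphic on $\mathbb C\setminus0$, and $a_j\to a$ locally uniformly. For $z>0$ we have $v>0$, so neither $a_j$ nor $b_j$ vanishes identically.

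Given the first $j$ terms, choose $n=n_{j+1}$ with $a_j(-n)b_j(-n)\ne0$. Put $z=-n+\zeta/y_{j+1}$ and let $y_{j+1}\to\infty$. On the support of the new bump, $v=b_j(z)e^{-zy}(1+o(1))$. Hence, locally uniformly in $\zeta$,
$$a_{j+1}(z)\longrightarrow a_j(-n)-\frac{b_j(-n)}{2n}\,e^{-2\zeta}\int e^{2ny}\eta(y)\,dy .$$
The limit has infinitely many zeros. By Hurwitz's theorem, for large $y_{j+1}$ there are at least $e^{n^2}$ disjoint discs in $\{|z+n|<1/n\}$, each containing a zero of $a_{j+1}$ and having none on its boundary.

On the discs chosen at earlier stages, $-n+1<\operatorname{Re}z<0$. There $a_{j+1}-a_j=O(e^{-2y_{j+1}})$. Choose $y_{j+1}$ so large that, on the boundary of each disc from a stage $i\le j$, this difference is less than $2^{-j-1}$ times the minimum of $|a_i|$ on that boundary.

By Rouché's theorem, $a$ has a zero in every chosen disc. So for each $j\geq2$ there are at least $e^{n_j^2}$ frequencies within distance $1/n_j$ of $-in_j$. This contradicts every polynomial bound.

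If $\varphi\ge0$ is non-zero and supported in $(0,T)$, then for large $j$ each of these frequencies satisfies $|\int e^{-i\lambda t}\varphi\,dt|\ge ce^{-Tn_j}$. The series of absolute values therefore diverges. ∎
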